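\documentclass[11pt,letterpaper]{amsart}

\usepackage{amsfonts,amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cF{\mathcal F}
\def\cS{\mathcal S}
\def\1{\mathbf 1}

\title{Every large integer is a sum of a prime and two palindromes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $g\ge 3$, we show that every large integer is a sum of a prime and two base $g$ palindromes, and that infinitely many primes are sums of two base $g$ palindromes. For $g\ge 2$, we show that a positive proportion of integers are sums of a square and a base $g$ palindrome.
\end{abstract}

\maketitle

Let $g\ge 2$ be a fixed base and write $\overline{a_n\ldots a_0}=\sum_i a_ig^i$. A positive integer is a {\em base $g$ palindrome} if its string of digits is unchanged by reversal, and we denote the set of these integers by $P$. There are about $\sqrt X$ palindromes up to $X$, so it is natural to compare them with the squares. After earlier work of Banks \cite{Banks}, it was shown by Cilleruelo, Luca and Baxter \cite{CLB} that three palindromes represent every positive integer when $g\ge5$; smaller bases were treated in \cite{RSS}. The same authors proved that $P+P$ has at least $Xe^{-c\sqrt{\log X}}$ elements up to $X$ and asked if it has positive density. Zakharov \cite{Zakharov} showed that it has at most $X/\log^cX$ such elements, a counterpart of Landau's theorem on sums of two squares.

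Although sums of two squares have density zero, they include infinitely many primes, and Linnik \cite{Linnik} proved that every large integer is a sum of a prime and two squares. For palindromes, the known results in the direction of primes produce almost primes \cite{Col,TP} or square-free numbers \cite{JK}. We prove the analogues of both statements about squares:

\begin{theorem}\label{primes}
There is an absolute constant $C$ such that for every $g\ge 3$ and all large enough $N$ and $X$,
$$
\#\{p \text{ prime}:\ N-p\in P+P\}\ge \frac{N}{\log^CN},\qquad
\#\{p\le X \text{ prime}:\ p\in P+P\}\ge \frac{X}{\log^CX}.
$$
For $g=2$ the first bound holds for all large odd $N$.
\end{theorem}

Both bounds are best possible up to the value of $C$. The restrictions for $g=2$ are needed: binary palindromes are odd, so an even $N$ forces $p=2$, and this fails for most $N$ by \cite{Zakharov}.

Our second result is that the question of \cite{CLB} has a positive answer once one of the two palindromes is replaced by a square. Thus squares and palindromes each have a sumset of density zero, while the mixed sumset is as large as counting allows, up to a constant factor.

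\begin{theorem}\label{squares}
For every $g\ge2$ there is $c>0$ such that for all large enough $X$,
$$
\#\{n\le X:\ n=x^2+a \text{ for some } x\in\Z,\ a\in P\}\ge cX.
$$
\end{theorem}

The standard approach to adding squares to a set of size $\sqrt X$ uses Hooley's $\Delta$-function and loses a power of $\log\log X$, see \cite{BT}. We avoid this loss by exploiting the carries. Our methods do not reach the existence of infinitely many palindromic primes, which remains open.

Several ingredients have precedents. Reading digits from both ends goes back to \cite{CLB,RSS}. The use of carries in bilinear sums is due to Mauduit and Rivat \cite{MR1,MR2}, and was extended to automatic sequences by M\"ullner \cite{Mullner}. Our type I estimate follows the $L^1$ strategy used in \cite{Maynard}, and the sieve is that of Vinogradov in the form of \cite{DFI,Harman}. Proposition \ref{height} is a recurrence argument in the style of Eskin and Margulis \cite{EM}. We turn to the proofs.

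Put $[n]=\{0,\ldots,n-1\}$, $e(x)=e^{2\pi ix}$, $\phi(x)=\E_{a\in[g]}e(ax)$ and $W=g^2-1$, and let $\|x\|$ be the distance from $x$ to $\Z$. Implied constants and small constants $c>0$ may depend on $g$. If $D$ is a trigonometric polynomial with frequencies in $[0,Y]$ and the points $\theta_i$ are $\Delta$-separated modulo $1$, then
\begin{equation}\label{ls}
\sum_i|D(\theta_i)|^\nu\ll(\Delta^{-1}+Y)\int_0^1|D|^\nu\qquad(\nu=1,2).
\end{equation}
This is the large sieve; it follows from Gallagher's lemma (see \cite{Montgomery}) and Bernstein's inequality.

We also use the following observation, cf.\ \cite{Col,TP}. Given $\theta$ and $K$, put $x_j=\theta(g^j+g^{K-j})$. Call $j$ {\em quiet} if $\|x_j\|\le g^{-5}$ and {\em loud} otherwise, so that $|\phi(x_j)|\le1-c$ for loud $j$. We have
\begin{equation}\label{ident}
gx_{j+1}-x_j=W\theta g^j,\qquad gx_j-x_{j+1}=W\theta g^{K-j-1}.
\end{equation}
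If $j$ and $j+1$ are quiet, both numbers are at distance less than $g^{-2}$ from $\Z$. Since $\|gy\|=g\|y\|$ for $\|y\|\le g^{-2}$, it follows that
\begin{equation}\label{quiet}
\|W\theta g^j\|,\ \|W\theta g^{K-j}\|\le g^{-r}\quad\text{if all indices in $[j-r,j+r]$ are quiet.}
\end{equation}

\medskip

We begin with Theorem \ref{primes}. Let $L$ be a large odd integer and $X=g^L$. Let $d$ be the least even integer with $g^d\ge L^{C_0}$, where $C_0$ is a large absolute constant, and write $L=2k+d+1$. Note that $e^{-cd^2}$ is smaller than any fixed power of $g^{-d}$, while $g^{O(d^4)}=X^{o(1)}$. Let either $N=0$ or $2X\le N\le 2g^2X$, with $N$ odd if $g=2$. We can choose $n_0\equiv N\pm1\pmod{gW}$ with $n_0\not\equiv1\pmod g$. Put
$$
\cB=\{n\in[g^{L-1},2g^{L-1}):\ n\equiv n_0 \!\!\pmod{gW}\}.
$$
For $n\in\cB$ the number $|n-N|$ has order $X$ and is coprime to $gW$. Both bounds of the theorem follow, with $C=C_0+2$, once we show that
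\begin{equation}\label{goal}
\#\{n\in\cB\cap(P+P):\ |n-N|\text{ is prime}\}\gg g^{2k}/L.
\end{equation}

Let $\xi_j=g^j+g^{L-1-j}$ and $\zeta_j=g^j+g^{2k-j}$. Let $\rho\in\{0,1\}$ have the parity of $n_0$. Consider the palindromes
$$
a=\sum_{j<k}a_j\xi_j,\qquad b=\sum_{j<k}b_j\zeta_j+\rho g^k,\qquad a_j,b_j\in[g],
$$
where $a_0=1$ and $b_0\equiv n_0-1\pmod g$, so that $b_0\ne0$. Let $\cA$ be the set of such pairs with $a+b\equiv n_0\pmod W$. We have $a+b\equiv2\sum_j(a_j+b_j)g^j+\rho g^k\pmod W$. So the congruence can always be met by choosing $b_1$ and $b_2$, and $|\cA|\asymp g^{2k}$.

The idea is to describe the sums $a+b$ in two ways. As a sumset they have a Fourier transform which is a product, and this gives their distribution in progressions to moduli slightly beyond $\sqrt X$. They are also, with few exceptions, the integers accepted by an algorithm with small memory which reads the digits from the outside in. This algorithm forgets almost everything about the outer digits, and that gives cancellation in bilinear sums.

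Here is the algorithm. For $n\in[g^L]$ let $u_j$ be its digit in position $j$ and $v_j$ its digit in position $L-1-j$. Put $c_0=0$ and $B_j=0$ for $j<0$. Define the borrow
$$
\beta_j=\1\big[\,\overline{v_{j+1}\ldots v_{j+d-1}}<\overline{B_{j+1-d}\ldots B_{j-1}}\,\big],
$$
so that $\beta_{-1}=\beta_0=0$. In step $j=0,\ldots,k-1$ define $A_j$, then $B_j\in[g]$ and the carry $c_{j+1}$, by
\begin{equation}\label{step}
A_j=v_j-B_{j-d}-\beta_j+g\beta_{j-1},\qquad A_j+B_j+c_j=u_j+gc_{j+1}.
\end{equation}
Comparing the strings which define $\beta_{j-1}$ and $\beta_j$, we see that $A_j\in[g]$ with one exception: $A_j=-1$ if
\begin{equation}\label{illegal}
v_i=B_{i-d}\ \text{ for } j\le i\le j+d-2\quad\text{and}\quad v_{j+d-1}<B_{j-1}.
\end{equation}
Hence $c_j\in\{-1,0,1\}$. Summing (\ref{step}) gives
\begin{equation}\label{rem}
\begin{gathered}
n=\sum_{j<k}(A_j\xi_j+B_j\zeta_j)+g^kr,\\
r=\overline{v_k\ldots v_{k+d}}-g\cdot\overline{B_{k-d}\ldots B_{k-1}}+\beta_{k-1}g^{d+1}-c_k.
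\end{gathered}
\end{equation}
We say that $n$ is {\em accepted} if $r=\rho$, and we let $\cS$ be the set of accepted $n\in\cB$.

\begin{prop}\label{bij}
After deleting $O(Lg^{2k-d})$ elements from each of $\cA$ and $\cS$, the map $(a,b)\mapsto a+b$ is a bijection between them. In particular $|\cS|\asymp g^{2k}$.
\end{prop}

\begin{proof}
Delete the $O(Lg^{2k-d})$ pairs in which $d-1$ consecutive $a_j$ equal $g-1$. Take any other pair and let $n=a+b$. Write $b^{(j)}=\sum_{i<j}b_ig^{2k-i}$, so that $0\le b-b^{(j)}<g^{L-d-j}$. When $b-b^{(j)}$ is added to $a$, the carry stops before position $L-1-j$. Therefore
$$
\Big\lfloor\frac{n-b^{(j)}}{g^{L-1-j}}\Big\rfloor=\sum_{i\le j}a_ig^{j-i}.
$$
The case $j=0$ shows that $n\in\cB$. If $B_i=b_i$ for $i<j$, the left side equals $\sum_{i\le j}(v_i-B_{i-d})g^{j-i}-\beta_j=\sum_{i\le j}A_ig^{j-i}$. By induction $A_j=a_j$, and then $B_j=b_j$ by considering $n$ modulo $g^{j+1}$. So $n\in\cS$, and $n$ determines the pair.

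Conversely, by (\ref{rem}) an element of $\cS$ is determined by $(A_j,B_j)_{j<k}$, and it comes from a pair in $\cA$ unless some $A_j=-1$. In that case (\ref{illegal}) gives $\beta_i=1$ for $j\le i\le\min(j+d-2,k-1)$. If $j+d-2\ge k$, then $\beta_{k-1}=1$ and $v_k=B_{k-d}$, so $r\ge g^{d+1}-g^d-1>1$, which is impossible. So $j+d-2<k$ and $A_{j+1}=\ldots=A_{j+d-2}=g-1$. There are at most $\sum_{i\ge1}\binom ki g^{k-i(d-1)}\ll Lg^{k-d}$ such sequences $(A_j)$.
\end{proof}

Let a subscript $q$ select the elements for which $q$ divides $n-N$, where $n=a+b$ in the case of $\cA$. Put $\delta=\log(15/14)/(4\log g)$ and fix a small $0<\varepsilon\le\delta/20$. From now on implied constants may depend on $\varepsilon$.

\begin{prop}\label{typeI}
With $Q=X^{1/2+2\varepsilon}$ we have
$$
\sum_{q\le Q,\ (q,gW)=1}\Big||\cS_q|-\frac{|\cS|}q\Big|\ll\frac{g^{2k}}{L^2}.
$$
\end{prop}

\begin{proof}
For $t\le k-1$ let $F_t$ and $G_t$ be the products of $|\phi(\theta\xi_j)|$ and of $|\phi(\theta\zeta_j)|$ over $k-t\le j<k$. We first claim that
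\begin{equation}\label{L1}
\int_0^1F_tG_t\le g^{-(1+\delta)t}.
\end{equation}
Let $J$ consist of every second index in this range, with $|J|\ge t/2$, and let $\Pi=\prod_{j\in J}(1+\frac14\cos2\pi\theta\xi_j)$. We apply Cauchy--Schwarz to $F_t\Pi^{-1/2}\cdot G_t\Pi^{1/2}$.

There is no nontrivial relation $\sum\gamma_j\zeta_j+\sum_{j\in J}\gamma_j'\xi_j=0$ with $|\gamma_j|<g$ and $|\gamma_j'|\le1$. Indeed, let $i$ be the least index involved. Reduction modulo $g^{i+1}$ shows that $\gamma'_i\ne0$. Then the second sum exceeds $g^{L-2-i}$ in absolute value, while the first is less than $g^{L-d-i}$. Hence $\int G_t^2\Pi=g^{-t}$.

There is also no nontrivial relation $\sum\gamma_j\xi_j=0$ with $|\gamma_j|\le g$: the first nonzero coefficient must be $\pm g$, and then its term outweighs the others. Now $\Pi^{-1}\le\prod_{j\in J}\frac{16}{15}(1-\frac14\cos2\pi\theta\xi_j)$. Moreover $|\phi(x)|^2(1-\frac14\cos2\pi x)$ has degree $g$ and constant term $\frac1g-\frac{g-1}{4g^2}\le\frac7{8g}$. Thus $\int F_t^2\Pi^{-1}\le g^{-t}(14/15)^{|J|}$, which proves (\ref{L1}).

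Next let $C_1$ be any constant and let $\tau$ be the divisor function. All moduli below are coprime to $gW$. Detecting congruences with additive characters and reducing fractions, we get
\begin{multline}\label{pairs}
g^{-2k}\sum_{q\le Q}\tau(q)^{C_1}\Big||\cA_q|-\frac{|\cA|}q\Big|\\
\ll L^{O(1)}\max_{u\in[W]}\sum_{1<q\le Q}\frac{\tau(q)^{C_1}}q\sum_{\substack{s\in[q]\\ (s,q)=1}}(F_{k-1}G_{k-1})\Big(\frac sq+\frac uW\Big).
\end{multline}
At these points $\|W\theta g^j\|\ge1/q$ for all $j$. By (\ref{quiet}) with $K=L-1$, a run of quiet indices has length $O(\log q)$. So for $q\le\exp(L^{1/3})$ we have $F_{k-1}(\theta)\le\exp(-cL^{2/3})$.

For a larger range $R<q\le2R$ take $t=\min(\lfloor\log_gR\rfloor,k-1)$, so that $R^{1-5\varepsilon}\ll g^t\le R$. We have $F_{k-1}G_{k-1}\le F_tG_t=|D(g^{k-t}\theta)|$ for a trigonometric polynomial $D$ of degree $O(g^{2t+d})$. Multiplication by $g^{k-t}$ permutes the fractions $s/q$ modulo $1$. By (\ref{ls}) and (\ref{L1}), this range contributes
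$$
\ll R^{-1+o(1)}g^dR^2g^{-(1+\delta)t}\ll g^dR^{-\delta/2}.
$$
So (\ref{pairs}) is $O(\exp(-L^{1/4}))$.

To pass from $\cA$ to $\cS$ we bound the sum of $\tau(|n-N|)$ over the elements deleted in Proposition \ref{bij}. An inequality of van der Corput and Landreau \cite{Landreau} states that $\tau(m)^2\ll\sum_{q\mid m,\,q\le m^{1/3}}\tau(q)^{C_1}$ for an absolute constant $C_1$. With (\ref{pairs}) this gives $\sum_{\cA}\tau(|n-N|)^2\ll g^{2k}L^{C_2}$, where $C_2$ is absolute. By Cauchy--Schwarz the deleted pairs contribute $O(g^{2k-d/2}L^{C_2+1})$. By H\"older's inequality and the bound $\sum_{m\ll X}\tau(m)^4\ll XL^{15}$, the deleted elements of $\cS$ contribute $O(g^{2k-d/2}L^5)$. The change in the main terms is $O(L^2g^{2k-d})$. It remains to take $C_0$ large.
\end{proof}

We now study what the algorithm remembers. Its {\em state} at time $j$ is
$$
x=(c_j;\ B_{j-d},\ldots,B_{j-1};\ v_j,\ldots,v_{j+d-2}),
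$$
which takes at most $3g^{2d}$ values and determines $\beta_{j-1}$. Step $j$ reads the digits $u_j$ and $v_{j+d-1}$, and at the end two more digits are read to compute $r$. The digits which are unread at time $j$ form the number
$$
z_j(n)=\lfloor n/g^j\rfloor \bmod Z_j,\qquad Z_j=g^{2(k-j+1)}.
$$
For any state $x$, let $\chi_{j,x}(z)$ indicate that the algorithm accepts when it is started from $x$ at time $j$ with unread digits $z$. If the digits being read are independent and uniform, then so are the successive $B_i$ and $v_{i+d-1}$, because $u_i\mapsto B_i$ is a bijection in each step.

One residue is never forgotten. Since $g^2\equiv1\pmod W$ and $d$ is even, (\ref{step}) shows that
$$
I_j(x)=\sum_{i=j-d}^{j-1}B_ig^i-\sum_{i=j}^{j+d-2}v_ig^i-\beta_{j-1}g^{j+1}-c_jg^j\ \bmod W
$$
increases by $u_jg^j-v_{j+d-1}g^{j+d-1}$ in step $j$. In particular, the state $x_j(n)$ reached on input $n$ satisfies
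\begin{equation}\label{inv}
I_j(x_j(n))\equiv(n\bmod g^j)-g^jZ_j\lfloor n/(g^jZ_j)\rfloor\pmod W.
\end{equation}
The next proposition says that nothing else is visible to linear phases. Put $h=k-10d^4$.

\begin{prop}\label{forget}
There is $c>0$ such that, with $\eta=e^{-cd^2}$, any two states with $I_h(x)=I_h(x')$ satisfy
$$
\sup_\theta\Big|\E_{z\in[Z_h]}\big(\chi_{h,x}(z)-\chi_{h,x'}(z)\big)e(\theta z)\Big|\ll\eta.
$$
\end{prop}

\begin{proof}
Fix $\theta$ and put $H_j(x)=\E_z\chi_{j,x}(z)e(\theta g^jz)$. We need to bound $H_h(x)-H_h(x')$. For $j<j'$ we have
\begin{equation}\label{rec}
H_j(x)=\E\,e(\theta y)H_{j'}(\tilde x),\qquad y=\sum_{j\le i<j'}\big(u_ig^i+v_{i+d-1}g^{L-i-d}\big),
\end{equation}
where $\tilde x$ is the state reached at time $j'$. In particular $\|H_j\|_\infty\le\|H_{j'}\|_\infty\le1$. We use the terms quiet and loud with $K=L-1$.

Suppose that $j\ge h+d$ is loud. Start from any state at time $j-d$. The event
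$$
B_{j-d}=B_{j-d+1}=0,\qquad v_{j+1}=1,\qquad u_j=v_j\in\{0,1\}
$$
has probability $2g^{-5}$. On this event exchange $(u_j,v_j)=(0,0)$ with $(1,1)$. Any comparison of strings which is still tied on reaching $v_j$ gives borrow $0$ in both cases. So no borrow changes and $\beta_{j-1}=\beta_j=0$. Then $A_j=v_j=u_j$, so $B_j$, $c_{j+1}$ and the state at time $j+1$ do not change either. On the other hand $y$ changes by $\xi_j$. By (\ref{rec}),
$$
\|H_{j-d}\|_\infty\le(1-c)\|H_{j+1}\|_\infty.
$$
Split $[h,k)$ into $d^2$ blocks of length $10d^2$. If each block has a loud index after its first $d$ elements, then $\|H_h\|_\infty\le e^{-cd^2}$ and we are done.

Otherwise there is an interval $[i,i+9d^2)$ of quiet indices. For $j$ in its middle third, (\ref{quiet}) shows that $\theta g^j$ and $\theta g^{L-1-j}$ are within $g^{-3d^2}$ of multiples of $1/W$. Their sum is within $g^{-5}$ of an integer. So there is $s\in\Z$ such that, modulo $1$ and throughout the middle third,
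$$
\theta g^j\equiv sg^j/W+O(g^{-3d^2}),\qquad\theta g^{L-1-j}\equiv-sg^j/W+O(g^{-3d^2}).
$$
Taking $i_0=i+3d^2$ and $i_1=i+5d^2$ in (\ref{rec}), we obtain
$$
H_{i_0}(x)=e(-sI_{i_0}(x)/W)\,\E\,e(sI_{i_1}(\tilde x)/W)H_{i_1}(\tilde x)+O(g^{-d^2}).
$$

The law of $\tilde x$ hardly depends on $x$. To see this, couple two runs so that they produce the same new digits $B_j$ and $v_{j+d-1}$. From time $i_0+d$ on, their states differ only in the carry, by at most $2$, and they produce the same $A_j$. The carries can still differ at time $i_1$ only if the number $\overline{u_{i_1-1}\ldots u_{i_0+d}}$ of the first run is within $2$ of its least or greatest possible value. This has probability $O(g^{-d^2})$.

Thus $H_{i_0}(x)=\gamma e(-sI_{i_0}(x)/W)+O(g^{-d^2})$ with $\gamma$ independent of $x$. Finally apply (\ref{rec}) between the times $h$ and $i_0$. The increment of $I$ depends only on the digits read, so $H_h(x)=\gamma'e(-sI_h(x)/W)+O(g^{-d^2})$ with $\gamma'$ independent of $x$.
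\end{proof}

For the bilinear sums we need to know that middle digits of products are equidistributed. Below $m$ runs over $(M,2M]$ and $n=N\pm m\ell$, where the sign is $+$ if $N=0$ and $-$ otherwise.

\begin{prop}\label{middle}
Let $M\ge X^\varepsilon$, $g^j>4MX^\varepsilon$ and $T=g^jZ\le X$. For any $Z$-periodic functions $\Delta_m$ bounded by $1$,
$$
\E_{\ell\bmod T}\Big|\E_m\big(\Delta_m(\lfloor n/g^j\rfloor)-\E\Delta_m\big)\Big|\ll X^{-\varepsilon/3}.
$$
\end{prop}

\begin{proof}
Expand $\Delta_m(\lfloor n/g^j\rfloor)-\E\Delta_m=\sum_{0<|t|\le T/2}\gamma_{m,t}e(tn/T)$. Summing a geometric series gives $|\gamma_{m,t}|\ll|\widehat\Delta_m(t\bmod Z)|\,Z/|t|$. So the part with $|t|>ZX^\varepsilon$ has mean square $O(X^{-\varepsilon})$ over $n$ modulo $T$. For fixed $m$, the number $n$ is uniform on a coset of a subgroup of index $(m,T)$. Hence this part contributes $\ll X^{-\varepsilon/2}\E_m(m,T)^{1/2}\ll X^{-\varepsilon/3}$.

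In the remaining part $|tm|<T/2$. By Parseval's identity in $\ell$ and the divisor bound, its mean square is at most
$$
M^{-2}\sum_{w\ne0}\Big(\sum_{tm=w}|\gamma_{m,t}|\Big)^2\ll X^{o(1)}M^{-1}.\qedhere
$$
\end{proof}

\begin{prop}\label{typeII}
There is $\kappa\in[0,1]$ with $|\cS|=\kappa|\cB|+O(X\eta)$ such that for $X^\varepsilon\le M\le X^{1/3-\varepsilon}$ and any coefficients $\alpha_m,\alpha'_\ell$ bounded by $1$,
$$
\sum_{m,\ell}\alpha_m\alpha'_\ell\,(\1_\cS-\kappa\1_\cB)(N\pm m\ell)\ll X\eta^{1/5}.
$$
\end{prop}

\begin{proof}
Choose one state for each value of $I_h$, and let $x^*$ be the chosen state with $I_h(x^*)=I_h(x)$. Let $\Omega=[g^{L-1},2g^{L-1})$. For $n\in\Omega$ put
$$
f(n)=(\chi_{h,x}-\chi_{h,x^*})(z_h(n)),\qquad x=x_h(n),
$$
and let $f=0$ outside $\Omega$. For $n\in\cB$ the residue of $n$ modulo $W$ is known. So by (\ref{inv}), the state $x^*$ is determined by $\lfloor n/g^h\rfloor$ modulo $WZ_h$. Therefore, for $n\equiv n_0\pmod{gW}$,
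\begin{equation}\label{split}
(\1_\cS-\kappa\1_\cB)(n)=f(n)+\1_\Omega(n)\big(G(\lfloor n/g^h\rfloor)-\kappa\big),
\end{equation}
where $G$ takes values in $\{0,1\}$ and has period $WZ_h=X^{o(1)}$, and where we define $\kappa=\E G$.

Sum (\ref{split}) over $\cB$. The second term contributes $O(X^{1/2+o(1)})$. In the first we fix the digits outside $z_h(n)$ and detect the congruence modulo $W$ by characters. Proposition \ref{forget} then gives $O(X\eta)$. This proves the formula for $|\cS|$.

In the bilinear sum we split $m$ and $\ell$ into classes modulo $gW$, so that we may use (\ref{split}). For its second term, cut the range of $\ell$ into blocks of length $T=g^hWZ_h$. For each $m$ the factor $\1_\Omega$ is constant on all but $O(1)$ blocks. Applying Proposition \ref{middle} in each block, we get $O(X^{1-\varepsilon/3}+MT)$, which is acceptable.

It remains to treat $f$. Put $R=\lfloor\eta^{-1/2}\rfloor=X^{o(1)}$, and choose $j$ so that $Z=Z_j$ satisfies $R^2M\le Z<g^2R^2M$. Then $0\le j\le h$. Since $g^{2j}Z=X^{1+o(1)}$ and $M\le X^{1/3-\varepsilon}$, we have $g^j>4MX^\varepsilon$ and $T=g^jZ\le X/M$. Splitting according to the state at time $j$, we write $f$ as a sum of at most $3g^{2d}$ products $U(n)V(z_j(n))$. Here $U$ takes values in $\{0,1\}$ and depends only on $n\bmod g^j$ and $\lfloor n/T\rfloor$, while $V$ is a real function on $\Z/Z\Z$ bounded by $1$. Fixing the digits read between the times $j$ and $h$ and using Proposition \ref{forget}, we see that $\|\widehat V\|_\infty\ll\eta$.

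Let $\Sigma$ be the bilinear sum of one such product. Replace $\ell$ by $\ell+tg^j$ and average over $t\in[R]$. We may let $\ell$ run over an interval whose length is $O(X/M)$ and divisible by $T$. Write $z=z_j(N\pm m\ell)$. If $2RM\le z<Z-2RM$, the shift leaves $U$ unchanged and replaces $z$ by $z\pm tm$. By Proposition \ref{middle}, this condition fails for a proportion $O(1/R)$ of the pairs $(m,\ell)$. So
$$
|\Sigma|/X\ll\E_{m,\ell}\big|\E_t\,\alpha'_{\ell+tg^j}V(z\pm tm)\big|+1/R.
$$
Put $\Gamma(y)=\E_{w\in[Z]}V(w)V(w+y)$. By Cauchy--Schwarz and a second use of Proposition \ref{middle},
\begin{align*}
(|\Sigma|/X)^2&\ll\E_{t,t'}\E_\ell\big|\E_mV(z\pm tm)V(z\pm t'm)\big|+R^{-2}\\
&\ll\max_{t\ne t'}\E_m|\Gamma((t-t')m)|+R^{-1}.
\end{align*}
The numbers $(t-t')m$ are distinct modulo $Z$, and $\sum_y|\Gamma(y)|^2=Z\sum|\widehat V|^4\ll Z\eta^2$. Hence the maximum is $\ll(Z/M)^{1/2}\eta\ll R\eta$. We conclude that $\Sigma\ll X\eta^{1/4}$, and $g^{2d}\eta^{1/4}\ll\eta^{1/5}$.
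\end{proof}

We can now detect primes. Let $z=X^{1/3-2\varepsilon}$, and let $\omega(m)$ be the number of primes in $[z,2g\sqrt X]$ which divide $m$. Put $\psi(m)=1-\omega(m)$ if $m$ has no prime factor below $z$, and $\psi(m)=0$ otherwise. On the numbers $m=|n-N|$ with $n\in\cB$, the function $\psi$ is bounded, equals $1$ at primes and is at most $0$ at composites. It is negative only at products of three primes which are all at least $z$, and at products of two primes of order $\sqrt X$. By the estimates of Chebyshev and Mertens there are $O(\varepsilon X/L)$ such numbers for large $X$, with an implied constant independent of $\varepsilon$. So for small enough $\varepsilon$ the prime number theorem in progressions gives
\begin{equation}\label{model}
\sum_{n\in\cB}\psi(|n-N|)\gg X/L.
\end{equation}

Write $\psi(m)=(1-\omega(m))\sum\mu(w)$, where $w$ runs over the divisors of $m$ composed of primes below $z$. The terms with $w\le X^\varepsilon$ have the form $\sum_{q\le Q}\lambda_q\1_{q\mid m}$ with $|\lambda_q|\le1$. Since $|\cB_q|=|\cB|/q+O(1)$ for $(q,gW)=1$, Propositions \ref{typeI} and \ref{typeII} show that their sum against $\1_\cS-\kappa\1_\cB$ is $O(g^{2k}/L^2)$.

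For $w>X^\varepsilon$, multiply the primes of $w$ in increasing order until the product $w_1$ first exceeds $X^\varepsilon$. Then $X^\varepsilon<w_1\le X^{1/3-\varepsilon}$. Summing over the remaining factor of $w$, we find that these terms add up to
$$
\sum_{w_1\ell=m}\mu(w_1)(1-\omega(\ell))\,\1[\pi(\ell)\le\pi(w_1)].
$$
Here $w_1$ runs over all products which can arise in this way, and $\pi(\ell)$ denotes the largest prime factor of $\ell$ below $z$, or $1$ if there is none. The last indicator equals $\int_0^1D(\theta)e(\theta\pi(w_1)-\theta\pi(\ell))\,d\theta$ with $D(\theta)=\sum_{0\le i\le z}e(-i\theta)$, and $\int|D|\ll L$. After a dyadic decomposition, Proposition \ref{typeII} bounds the sum of these terms against $\1_\cS-\kappa\1_\cB$ by $O(L^2X\eta^{1/5})$.

Since $\kappa X\asymp|\cS|\asymp g^{2k}$, these two estimates and (\ref{model}) give
$$
\#\{n\in\cS:\ |n-N|\text{ is prime}\}\ge\kappa\sum_{n\in\cB}\psi(|n-N|)-O(g^{2k}/L^2)\gg g^{2k}/L.
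$$
By Proposition \ref{bij}, all but $O(Lg^{2k-d})$ of these $n$ lie in $P+P$. This proves (\ref{goal}) and Theorem \ref{primes}.

\medskip

We move on to Theorem \ref{squares}, keeping only the notation introduced up to (\ref{quiet}). Let $P_t^*$ be the set of the $g^t$ numbers given by palindromic strings of length $2t$, with leading zeros allowed. Put
$$
\Phi_t(\theta)=\big|\E_{a\in P_t^*}e(a\theta)\big|^2=\prod_{j<t}\big|\phi(\theta(g^j+g^{2t-1-j}))\big|^2.
$$
For $H=g^m$ we have $\Phi_{t+m}(\theta)=\Psi(\theta)\Phi_t(H\theta)$, where $\Psi\le1$ is the product of the first $m$ factors. Let $\cF_r$ be the set of reduced fractions $s/q\in[0,1)$ with $g^r\le q<g^{r+1}$ and $(q,g)=1$. Multiplication by $g$ permutes $\cF_r$ modulo $1$, and (\ref{ls}) gives
\begin{equation}\label{critical}
\sum_{\theta\in\cF_r}\Phi_r(\theta)\ll g^r.
\end{equation}
Used in a second moment argument, this bound would lose a factor $\log X$, because each $r$ would contribute the same amount. We will gain a constant factor from each additional pair of digits. Roughly speaking, a fraction can escape this gain only if its first digits are almost constant, and the large sieve is far from sharp on such a small set of fractions.

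A {\em cell of level $t$} is an interval $J=[yg^{-2t},(y+1)g^{-2t})$ with $y\in[g^{2t}]$. Its weight is $w(J)=g^{-t}\sup_J\Phi_t$. By (\ref{ls}), the total weight of the cells of any level is $O(1)$. If $J$ has left endpoint $\omega$, its {\em children} are the cells $J_{a,b}$ of level $t+m$ with left endpoints
$$
\theta_{a,b}=(a+\omega_b)/H,\qquad\omega_b=\omega+bg^{-2t}/H,\qquad a,b\in[H].
$$
Each cell of level $t+m$ is the child of one cell of level $t$. On $J_{a,b}$ we have
$$
\Psi=\Big|\E_{u\in[H]}e\Big(\frac{u(a+x)+u^*(b+y)}H\Big)\Big|^2
$$
for some $x,y\in[0,1]$, where $u^*$ is the reversal of the $m$ digits of $u$. Expand in powers of $x$ and $y$, and apply Minkowski's inequality and Parseval's identity in $a$ or in $b$. This shows that all row and column sums of the matrix $(\sup_{J_{a,b}}\Psi)_{a,b}$ are $O(1)$. Hence
\begin{equation}\label{rows}
\sum_aw(J_{a,b})\ll w(J)/H,\qquad\sum_bw(J_{a,b})\ll w(J)/H.
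\end{equation}

For $v=(q,s)\in\Z^2$ put $|v|_{t,\theta}=\max(g^{-t}|q|,\ g^t|q\theta-s|)$. Moving $\theta$ within a cell of level $t$ changes this norm by a factor of at most $2$, and $|\det(v,v')|\le2|v|_{t,\theta}|v'|_{t,\theta}$. Let $\lambda(J)$ be the least norm of a nonzero vector at the left endpoint of $J$. Cells with small $\lambda$ are rare:

\begin{prop}\label{height}
The sum $\Sigma_t=\sum_Jw(J)\lambda(J)^{-1/10}$ over the cells of level $t$ is bounded uniformly in $t$.
\end{prop}

\begin{proof}
Let $H$ be large, $\lambda=\lambda(J)$ and $\lambda'=\lambda(J_{a,b})$, and let $(q',s')$ attain $\lambda'$. The vector $v=(q',Hs'-aq')$ satisfies
$$
g^{-t}|q'|\le H\lambda',\qquad g^t|q'\omega_b-(Hs'-aq')|\le\lambda'.
$$
In particular $\lambda'\ge\lambda/(2H)$, so the children of cells with $\lambda>H^{-2}$ contribute $O_H(1)$ to $\Sigma_{t+m}$.

Suppose that $\lambda\le H^{-2}$ and $\lambda'\le H^{1/4}\lambda$. Let the primitive vector $(q,s)$ attain $\lambda$. Its determinant with $v$ is at most $4H^{5/4}\lambda^2<1$ in absolute value, so $v=f\cdot(q,s)$ for a nonzero integer $f$. Then $H$ divides $f(s+aq)$, and $|f|g^t|q\omega_b-s|\le H^{1/4}\lambda$. It follows that
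$$
\gcd(H,s+aq)\ge H^{1/4}\qquad\text{or}\qquad g^t|q\omega_b-s|\le H^{-1/2}\lambda.
$$
The first condition holds for $O(H^{4/5})$ values of $a$, by the divisor bound. The second holds for $O(H^{1/2})$ values of $b$, since $g^t(q\omega_b-s)=y+xb/H$ with $\max(|x|,|y|)=\lambda$. By (\ref{rows}), these children have total weight $O(H^{-1/5}w(J))$. All the others have $\lambda'>H^{1/4}\lambda$. Therefore
$$
\Sigma_{t+m}\le O\big(H^{-1/5}H^{1/10}+H^{-1/40}\big)\Sigma_t+O_H(1).
$$
Fix $H$ so large that the coefficient of $\Sigma_t$ is at most $1/2$, and iterate.
\end{proof}

\begin{prop}\label{gain}
For $0\le m\le r/2$ we have $\sum_{\theta\in\cF_r}\Phi_{r+m}(\theta)\ll g^re^{-cm}$.
\end{prop}

\begin{proof}
Put $Q=g^r$ and $H=g^m$. By (\ref{critical}) we may assume that $m$ is large. Let $\gamma>0$ be small. If at least $\gamma m$ of the first $m$ indices in $\Phi_{r+m}(\theta)$ are loud, then $\Psi(\theta)\le e^{-cm}$, and (\ref{critical}) handles these $\theta$. For any other $\theta$, (\ref{ident}) shows that $\|W\theta g^j\|<g^{-2}$ for all but $2\gamma m+2$ indices $j<m$. Each such inequality says that two consecutive digits of the fractional part of $W\theta$ are equal. For small $\gamma$ this leaves $O(H^{1/160})$ possibilities for its first $m$ digits. So these $\theta$ lie in $O(H^{1/160})$ intervals $I=[y/H,(y+1)/H)$, and it suffices to prove that
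\begin{equation}\label{local}
\sum_{\theta\in\cF_r\cap I}\Phi_r(H\theta)\ll QH^{-1/80}.
\end{equation}

Let $K=g^{\lfloor m/40\rfloor}$ and $g^t=Q/K$, so that $\Phi_r(H\theta)\le\Phi_t(KH\theta)$. For $\theta\in\cF_r\cap I$ with denominator $q$, write $KH\theta=Ky+\nu+s/q$ with $\nu\in[K]$ and $s\in[q]$. The points $s/q$ are distinct, and $s\equiv-(Ky+\nu)q\pmod H$. If two of them, $s_i/q_i$ and $s_j/q_j$, lie in one cell of level $t$, then $D_{ij}=s_iq_j-s_jq_i$ satisfies
$$
0<|D_{ij}|\ll K^2,\qquad D_{ij}\equiv(\nu_j-\nu_i)q_iq_j\pmod H.
$$
Hence $\nu_i\ne\nu_j$, and a cell contains at most $K$ points. Call a cell {\em rich} if it contains at least three. The cells which are not rich contribute $O(Q/K)$ to (\ref{local}), and a rich cell contributes at most $Q$ times its weight. So we need to show that the rich cells have total weight $O(H^{-1/80})$.

Take three points in a rich cell and form the vector
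$$
(q^*,s^*)=(\nu_3-\nu_1)D_{23}\,(q_1,s_1)-(\nu_3-\nu_2)D_{13}\,(q_2,s_2).
$$
The congruences above give $H\mid q^*$. Also $q^*\ne0$. Otherwise $q_1/(q_1,q_2)\ll K^3$, and since $(q_1,q_2)$ divides $D_{12}$ we would get $Q\ll K^5$, which is false. We have $q^*\ll K^3Q$, and $|q^*\theta-s^*|\ll K^5/Q$ for $\theta$ in the cell. Write the cell as a child $J_{a,b}$ of a cell $J$ of level $t'=t-m$. Then the nonzero integer vector $(q_0,s_0)=(q^*/H,\ s^*-aq^*/H)$ satisfies
\begin{equation}\label{vector}
g^{-t'}|q_0|\ll K^4,\qquad g^{t'}|q_0\omega_b-s_0|\ll K^4/H.
\end{equation}

By Proposition \ref{height} and (\ref{rows}), the children of cells with $\lambda(J)<H^{-1/8}$ have total weight $O(H^{-1/80})$. Now fix $J$ with $\lambda=\lambda(J)\ge H^{-1/8}$. By packing, there are $O(K^8/\lambda^2)$ vectors of norm $O(K^4)$ at its left endpoint. A nonzero vector satisfying (\ref{vector}) has $g^{-t'}|q_0|\ge\lambda/2$, so it satisfies (\ref{vector}) for only $O(K^4/\lambda)$ values of $b$. Thus the rich children of $J$ involve $O(K^{12}H^{3/8})=O(H^{3/4})$ values of $b$. By (\ref{rows}) their total weight is $O(H^{-1/4}w(J))$. Summing over $J$ completes the proof.
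\end{proof}

To finish, let $V=g^k$ with $k$ large. Consider the palindromes $1+ga+g^{2k+1}$ with $a\in P_k^*$, and the integers $x\in[V,2V]$ with $x\equiv1\pmod{2g}$. There are $\gg V^2$ pairs $(x,a)$, and each gives a sum of a square and a palindrome of size $O(V^2)$. Let $E$ be the number of solutions of $x^2+ga=x'^2+ga'$. In any solution, $v=(x+x')/2$ lies in $[V,2V]$, is coprime to $g$ and divides $a-a'$. Moreover $(v,a,a')$ determines the solution. Therefore
$$
E\le\sum_{\substack{V\le v\le2V\\(v,g)=1}}\frac{V^2}v\sum_{s\in[v]}\Phi_k(s/v)\ll V^2\sum_{r\le k+1}g^{-r}\sum_{\theta\in\cF_r}\Phi_k(\theta).
$$
The term $r=k+1$ of the last sum is $O(1)$ by (\ref{ls}). For $r\le k$ take $m=\min(\lfloor r/2\rfloor,k-r)$. Since $\Phi_k(\theta)\le\Phi_{r+m}(g^{k-r-m}\theta)$, Proposition \ref{gain} bounds the corresponding term by $O(e^{-cm})$. These bounds have a bounded sum, so $E\ll V^2$. By Cauchy--Schwarz there are $\gg V^4/E\gg V^2$ distinct sums. Taking the largest $k$ for which all of them are at most $X$ proves Theorem \ref{squares}.

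\end{document}
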